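\documentclass{article}
\title{Explicit reduction modulo all powers of $p$ of 2-dimensional crystalline representations.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathbf{V}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\tg}{\mathfrak{t}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\GQp}{\operatorname{Gal}(\Qpbar/\Q_p)}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Symm}{Symm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\St}{St}
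\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\def\smallmat#1#2#3#4{\bigl(\begin{smallmatrix}{#1}&{#2}\\{#3}&{#4}\end{smallmatrix}\bigr)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\maketitle

\begin{abstract}
Let $p\geq5$. We construct generators of the pseudo-deformation ring of $\Vbar_{k,a}$ whose values at the crystalline representation $V_{k,a}$ are given by the unit roots of at most four explicit determinants. This determines $V_{k,a}$ modulo every ideal, and gives an exact criterion for any two such representations to be congruent. There is no restriction on the weights, the slopes or the residual representation.
\end{abstract}

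\section{Introduction.}

Fix a prime $p\geq5$, and normalise the valuation on $\Qpbar$ by $v(p)=1$. Let $f$ be a normalised cuspidal eigenform of weight $k\geq2$, trivial character and level prime to $p$. Suppose that its $T_p$-eigenvalue $a$ satisfies $v(a)>0$ and $a^2\neq4p^{k-1}$. By work of Scholl and Faltings, the restriction of $\rho_f$ to $\GQp$ depends only on $k$ and $a$. It is the irreducible crystalline representation $V_{k,a}$ with Hodge--Tate weights $0$ and $k-1$ whose dual has crystalline Frobenius with characteristic polynomial $X^2-aX+p^{k-1}$. This description says very little about the integral structure of $V_{k,a}$.

Write $\Vbar_{k,a}$ for the semisimplified reduction of $V_{k,a}$. Let $\epsilon$ be the cyclotomic character, $\omega$ its reduction (or the Teichm\"uller lift of that), and $\mu_\lambda$ the unramified character with value $\lambda$ on a geometric Frobenius. Let $\ind(\omega_2^h)$ be the usual representation of niveau~2 with determinant $\omega^h$, and let $[n]\in\{0,\dots,p-2\}$ be the residue of $n$ modulo $p-1$. Our starting point is the main theorem of~\cite{BG}.

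\begin{theorem}[Buzzard--Gee]\label{thm:BG}
If $0<v(a)<1$, then $\Vbar_{k,a}\cong\ind(\omega_2^{[k-2]+1})$, unless $k\equiv3\bmod p-1$ and $\Vbar_{k,a}$ is $\omega\oplus\omega$ on inertia.
\end{theorem}

The ambiguous case was settled in~\cite{BG2}. There are now results for larger slopes \cite{BGR,GR,Ars,GM,BGV}, results for slopes which are large compared with $k$ \cite{BLZ,BeLe}, and an algorithm which computes $\Vbar_{k,a}$ for any given $k$ and $a$ \cite{Roz}. These concern the reduction modulo the \emph{maximal} ideal of $\Zpbar$, which forgets a great deal. In Theorem~\ref{thm:BG}, for instance, it usually forgets $a$ altogether.

For a proper ideal $I$ of $\Zpbar$, write $V\equiv V'\bmod I$ if the traces of $V$ and $V'$ agree modulo $I$. When the reductions are irreducible, this means that the stable lattices are isomorphic modulo~$I$.

\begin{question}
Where does $V_{k,a}$ lie in the deformation space of $\Vbar_{k,a}$? In particular, exactly when is $V_{k,a}\equiv V_{k',a'}\bmod I$?
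\end{question}

The closest earlier work that we know of is that of Torti~\cite{Tor}. Extending the local constancy theorems of Berger~\cite{Ber2}, he proves such a congruence when $(k',a')$ is sufficiently close to $(k,a)$. We shall answer the question for all weights and slopes, with no closeness assumption.

We first put the residual representation in a standard form. Set
$$\rhobar(r,0)=\ind(\omega_2^{r+1})\quad(0\leq r\leq p-2),\qquad
\rhobar(r,\lambda)=\mu_\lambda\omega^{r+1}\oplus\mu_{\lambda^{-1}}\quad(\lambda\neq0,\ 1\leq r\leq p-2).$$
Every $\Vbar_{k,a}$ has the form $\rhobar(r,\lambda)\otimes\omega^c$. Fix $\rhobar=\rhobar(r,\lambda)$. We call it \emph{scalar} if $(r,\lambda)=(p-2,\pm1)$ and \emph{cyclotomic} if $(r,\lambda)=(p-3,\pm1)$. Let $\F$ be a finite field containing $\F_{p^2}$ and $\lambda$, and put $\OO=W(\F)$. Let $R$ be the universal deformation ring over $\OO$ of the pseudocharacter $\tr\rhobar$, with determinant $\epsilon^{r+1}$.

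Throughout the paper $n=k-2$. For $x\in\Z_p^\times$ write $x=\omega(x)\langle x\rangle$. We extend characters of $\Z_p^\times$ to $\Q_p^\times$ by $p\mapsto1$, and regard them as Galois characters. If $n\equiv r+2c\bmod p-1$, put
$$\eta(x)=\omega(x)^{-c}\langle x\rangle^{(r-n)/2}.$$
When $\Vbar_{k,a}\cong\rhobar\otimes\omega^c$, the twist $V_{k,a}\otimes\eta$ defines a homomorphism $x_{k,a}:R\to\Zpbar$.

\begin{defn}\label{def:F}
A pair $(u,\kappa)\in\Z_p^\times\times\OO^\times$ is \emph{admissible} if $\kappa^2=u^{-r}$ and the following hold modulo $p$: $\kappa\neq-\lambda$; $\kappa\neq-\lambda^{-1}$ if $r=p-2$ and $\lambda\neq0$; and $\kappa=-\lambda u$ if $\rhobar$ is cyclotomic.

Given such a pair, put $\gamma=(p-1)\kappa\,\eta(-u)$. Let $S_{ij}$ be the coefficient of $X^{n-i}Y^i$ in $(X+Y)^{n-j}((pu-1)X-Y)^j$, and set
$$F_{k,a}(t)=\det\Bigl((p^it+p^{n-i}t^{-1}-a)\delta_{ij}+\gamma S_{ij}\Bigr)_{0\leq i,j\leq n,\ \ i\equiv j\equiv c\bmod p-1}.$$
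Let $P^{u,\kappa}_{k,a}$ be the monic polynomial whose roots are the roots of $F_{k,a}$ of valuation zero.
\end{defn}

Thus $\gamma/(p-1)$ is a square root of $u^{-n}$, the $S_{ij}$ are essentially values of Krawtchouk polynomials, and the matrix has about $k/(p-1)$ rows.

\begin{theorem}\label{thm:main}
For each admissible pair there is a monic polynomial $P^{u,\kappa}\in R[t]$, of degree $1$ or $2$, such that the following hold.

(1) For all $k\geq2$, all $a$ with $v(a)>0$, and all $c$ with $\Vbar_{k,a}\cong\rhobar\otimes\omega^c$, we have $x_{k,a}(P^{u,\kappa})=P^{u,\kappa}_{k,a}$.

(2) The coefficients of the $P^{u,\kappa}$ generate $R$ topologically over $\OO$. At most four pairs are needed; they depend only on $\rhobar$, and are listed in \S\ref{sec:tangent}.
\end{theorem}

\begin{corollary}\label{cor:cong}
Suppose that $\Vbar_{k,a}\cong\Vbar_{k',a'}\cong\rhobar\otimes\omega^c$. Then $V_{k,a}\equiv V_{k',a'}\bmod I$ if and only if $p(k-k')\in I$ and $P^{u,\kappa}_{k,a}\equiv P^{u,\kappa}_{k',a'}\bmod I$ for these at most four pairs.
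\end{corollary}

For most $\rhobar$ the polynomials are linear, and the roots of three of them are coordinates on $\operatorname{Spf}R$. In these fixed coordinates the points $x_{k,a}$ of any one weight lie on an algebraic curve, obtained by eliminating $a$ from three equations $F_{k,a}=0$. In the range of Theorem~\ref{thm:BG} the roots have a closed form modulo $p$, which gives the following.

\begin{corollary}\label{cor:small}
Suppose that $r=[k-2]=[k'-2]\geq2$ and that $v(a),v(a')\in(0,1)$. Put
$$y(k,a)=\frac{r+2-k}{r}\cdot\frac{pa}{a^2-\delta_{r,2}\binom{k-2}{2}p^2}.$$
If $p\in I$, then $V_{k,a}\equiv V_{k',a'}\bmod I$ if and only if $a\equiv a'$ and $y(k,a)\equiv y(k',a')\bmod I$. In particular $V_{k,a}$ is congruent modulo $p/a$ to the Fontaine--Laffaille representation $V_{r+2,a}$, and this modulus is optimal if $p\nmid k-r-2$.
\end{corollary}

Theorem~\ref{thm:main} takes $\Vbar_{k,a}$ as its input and computes everything beyond it. We do not treat $p=2$ or $p=3$.

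The proof uses the $p$-adic Langlands correspondence, as does~\cite{BG}. We restrict representations of $\GL_2(\Q_p)$ to a subgroup which is discrete and cocompact modulo the centre, and take homology twisted by a character depending on $t$. For the representation attached to $V_{k,a}$, this homology is presented by the matrix above. On the block of $\rhobar$ it is an exact functor, so the work of Pa\v{s}k\={u}nas~\cite{Pas} shows that $t$ acts through universal quantities. That these generate $R$ is a statement about tangent vectors, and we check it using weights $k\leq3p+1$.

Our determinants are modelled on Ihara's zeta function and on the Alexander polynomial. Pa\v{s}k\={u}nas's theory is also used in~\cite{LTXZ} to study crystalline representations through characteristic series of Hecke operators.

\section{The $p$-adic Langlands correspondence and the ring $R$.}

This section collects the results that we quote. Put $G=\GL_2(\Q_p)$ and $K=\GL_2(\Z_p)$, and let $Z$ be the centre of $G$. A matrix $g$ acts on $\Symm^n$, which has basis $e_i=X^{n-i}Y^i$, by $(gf)(X,Y)=f((X,Y)g)$. For a representation $W$ of $K$ let $I(W)=\ind_{KZ}^GW$ be the compact induction, with $p\in Z$ acting trivially. The Hecke operator on $I(\Symm^n)$ is
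$$T[g,f]=\sum_{h\in K\smallmat p001K/K}[gh,(ph^{-1})f].$$
Write $\sigma_n=\Symm^n\F^2$ and $\pi(s,\nu,\chi)=(I(\sigma_s)/(T-\nu))\otimes\chi\circ\det$.

Put $\pi=\pi(r,\lambda,1)$ and, if $\lambda\neq0$, put $\pi'=\pi([p-3-r],\lambda^{-1},\omega^{r+1})$. These are irreducible, except that in the cyclotomic case $\pi'$ has two factors, $\chi_0=\mu_\lambda\omega^{-1}\circ\det$ and $\St\otimes\chi_0$. Let $\BB$ be the category of smooth $\OO[G]$-modules of finite length with central character $\epsilon^r$, all of whose Jordan--H\"older factors occur in $\pi$ or $\pi'$. Injective envelopes are taken in the category of unions of such modules.

Let $\VV$ be Colmez's exact functor from $\BB$ to Galois representations~\cite{Col}. It is faithful outside the cyclotomic case, and $\VV(\pi)$ is one-dimensional if $\lambda\neq0$. The next theorem is contained in \cite[Theorems 1.5--1.7, \S\S9--10 and Appendix B]{Pas}; see also \cite[Theorems 1.2 and 1.4]{PT}.

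\begin{theorem}[Pa\v{s}k\={u}nas]\label{thm:pas}
(1) The ring $R$ acts naturally on the objects of $\BB$. The universal trace of $g\in\GQp$ acts on $\VV(\Pi)$ as $g+\epsilon^{r+1}(g)g^{-1}$.

(2) Suppose that $\rhobar$ is not scalar. Let $J$ be the injective envelope of $\pi$, or of $\pi'$ if that is irreducible. Then $R\to\End(J)$ is an isomorphism.

(3) If $\rhobar$ is neither scalar nor cyclotomic, then $R\cong\OO[[X_1,X_2,X_3]]$. If it is cyclotomic, then $R\cong\OO[[c_0,c_1,d_0,d_1]]/(pc_0+c_0d_0+c_1d_1)$.

(4) If $\rhobar$ is scalar, the endomorphism ring of the functor $\VV$ from $\BB$ to $\OO$-modules is the Cayley--Hamilton quotient $\CC$ of $R[[\GQp]]$. It is local, and its maximal ideal $\mathfrak n$ satisfies $\dim\mathfrak n/(p,\mathfrak n^2)=2$.
\end{theorem}

Let $E$ be a finite extension of $\OO[1/p]$ containing $a$. Let $\Theta_{k,a}$ be the maximal torsion-free quotient of $I(\Symm^n\OO_E^2)/(T-a)$, twisted by $\eta\circ\det$. Its central character is $\epsilon^r$.

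Suppose that $v(a)>0$, that $\Vbar_{k,a}\cong\rhobar\otimes\omega^c$, and that the roots of $X^2-aX+p^{k-1}$ do not have ratio $1$ or $p^{\pm1}$. By \cite{BB,Ber,Col}, the reduction of $\Theta_{k,a}$ has the same Jordan--H\"older factors as $\pi$ if $\lambda=0$, and as $\pi\oplus\pi'$ otherwise. Moreover its completion is a lattice in an irreducible admissible Banach representation, which $\VV$ sends to $V_{k,a}\otimes\eta$. By irreducibility and Theorem~\ref{thm:pas}(1), $R$ acts on this completion through $x_{k,a}$.

We also need some reductions in small weight. Parts (1)--(3) below are in \cite[Th\'eor\`eme 3.2.1]{Ber}, and part (4) is a case of \cite[Theorem 1.1]{BGR}.

\begin{theorem}\label{thm:known}
(1) If $k\leq p+1$ then $\Vbar_{k,a}\cong\ind(\omega_2^{k-1})$.

(2) If $v(A)\geq0$ then $\Vbar_{p+2,pA}\cong\mu_\nu\omega\oplus\mu_{\nu^{-1}}\omega$, where $\nu+\nu^{-1}\equiv A$.

(3) If $p+3\leq k\leq2p$ and $v(A)=0$ then $\Vbar_{k,pA}\cong\mu_\nu\omega^{k-2}\oplus\mu_{\nu^{-1}}\omega$, where $\nu\equiv(k-1)A$.

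(4) Let $v(A)=0$ and let $\nu$ be the reduction of $\frac23(A-A^{-1})$. Then $\Vbar_{3p+1,pA}$ is $\ind(\omega_2)\otimes\omega$ if $\nu=0$, and $\mu_\nu\omega^2\oplus\mu_{\nu^{-1}}\omega$ otherwise.
\end{theorem}

\section{Lemmas about the homology of a cocompact subgroup.}

Fix an admissible pair $(u,\kappa)$. Put
$$H=\left\{\smallmat100z:z^{p-1}=1\right\},\qquad\beta=\smallmat100p,\qquad\iota=\smallmat1{pu-1}1{-1},$$
so that $\iota^2=pu$. Let $\Gamma$ be the subgroup of $G$ generated by $Z$, $H$, $\beta$ and $\iota$.

\begin{lemma}\label{lem:tree}
We have $\Gamma/Z=(H\times\beta^{\Z})*(\Z/2\Z)$, with $\iota$ generating the second factor, and $\Gamma/ZH\to G/KZ$ is a bijection.
\end{lemma}
\begin{proof}
Let $\Gamma'$ be the abstract free product. Consider the graph with vertex set $\Gamma'/H$ whose edges are the translates of $\{H,\beta H\}$ and $\{H,\iota H\}$. By the normal form in a free product it is a tree, and it is $(p+1)$-regular. The matrices $\beta$, $p\beta^{-1}$ and $hp\iota^{-1}$ for $h\in H$ represent $K\smallmat p001K/K$, since their images modulo $p$ are the $p+1$ lines in $\F_p^2$. So the natural map from this tree to the Bruhat--Tits tree is a local isomorphism, and hence an isomorphism.
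\end{proof}

There is therefore a character $\psi:\Gamma\to\OO[t^{\pm1}]^\times$ with $\psi|_Z=\epsilon^r$, $\psi|_H=1$, $\psi(\beta)=t^{-1}$ and $\psi(\iota)=\kappa^{-1}$. For an $\OO[G]$-module $\Pi$ with central character $\epsilon^r$, put
$$H_i(\Pi)=H_i(\Gamma/Z,\Pi\otimes_\OO\psi^{-1}).$$

\begin{lemma}\label{lem:matrix}
Let $\Pi=I(\Symm^n)\otimes\eta\circ\det$, with coefficients in any $\OO$-algebra $\Lambda$. Then $H_i(\Pi)=0$ for $i>0$. The module $H_0(\Pi)$ is free over $\Lambda[t^{\pm1}]$ on the $e_i$ with $i\equiv c\bmod p-1$, and $T-a$ acts on it by the matrix of Definition~\ref{def:F}.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:tree}, $\Pi|_\Gamma$ is induced from $ZH$, and $H$ has order prime to $p$. The first two assertions follow from Shapiro's lemma. Now compute $T$ with the coset representatives above. The representative $p\beta^{-1}$ contributes $t\diag(p^i)$, and $\beta$ contributes $t^{-1}\diag(p^{n-i})$. Each of the other $p-1$ contributes $\kappa\eta(-u)(S_{ij})$, because $(S_{ij})$ is the matrix of $\iota$ and $\det\iota=-pu$.
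\end{proof}

\begin{lemma}\label{lem:exact}
The functor $H_0$ is exact on $\BB$. We have
$$H_0(\pi)=\F[t]/(t-\lambda-\kappa)\ \text{ if }r\geq1,\qquad H_0(\pi)=\F[t]/(t^2-\kappa t+1)\ \text{ if }r=0.$$
If $\lambda\neq0$ and $r=p-2$, then $H_0(\pi')=\F[t]/(t-\lambda^{-1}-\kappa)$. If $\lambda\neq0$ and $r\neq p-2$, then $H_0$ kills the Jordan--H\"older factors of $\pi'$.
\end{lemma}
\begin{proof}
The operator $T-\lambda$ is injective on $I(\sigma_r)$. So $H_*(\pi)$ is computed by multiplication by $t+\delta_{r,0}t^{-1}-\lambda-\kappa$ on $\F[t^{\pm1}]$, which is injective. If $r=p-2$ the same applies to $\pi'=\pi(r,\lambda^{-1},1)$.

If $r\neq p-2$, then no $i\in[0,p-3-r]$ is congruent to $-r-1$, so $H_*(\pi')=0$. In the cyclotomic case, $H$ acts non-trivially on $\chi_0\psi^{-1}$, while $\iota$ acts trivially because $\kappa\equiv-\lambda u$. The Mayer--Vietoris sequence of the free product gives $H_*(\chi_0)=0$, and hence $H_*(\St\otimes\chi_0)=0$.

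In all cases $H_1$ vanishes on the irreducible objects, and therefore on $\BB$.
\end{proof}

Suppose that $\Theta_{k,a}/p\in\BB$. By exactness, $\widehat H(\Theta_{k,a})=\varprojlim H_0(\Theta_{k,a}/p^m)$ is a finite free $\OO_E$-module.

\begin{lemma}\label{lem:charpoly}
The characteristic polynomial of $t$ on $\widehat H(\Theta_{k,a})$ is $P^{u,\kappa}_{k,a}$.
\end{lemma}
\begin{proof}
The module $H_0(\Theta_{k,a})$ is finitely generated over $\OO_E[t^{\pm1}]$, and $\widehat H(\Theta_{k,a})$ is its $p$-adic completion. By Lemma~\ref{lem:matrix}, $H_0(\Theta_{k,a})[1/p]$ is the cokernel of a matrix with determinant $F_{k,a}$. This determinant is non-zero, as its extreme coefficients are powers of $p$. Tensoring with the Tate algebra $E\langle t^{\pm1}\rangle$ retains exactly the generalised eigenspaces on which $t$ is a unit.
\end{proof}

\begin{proposition}\label{prop:one}
There are polynomials $P^{u,\kappa}$ satisfying part (1) of Theorem~\ref{thm:main}.
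\end{proposition}
\begin{proof}
Suppose first that $\rhobar$ is not scalar. Then the one or two eigenvalues of $t$ in Lemma~\ref{lem:exact} are distinct, and $H_0$ is the direct sum of the corresponding generalised eigenspaces. Each summand is an exact functor which has length one on one irreducible object and kills the others. Its Pontryagin dual is therefore represented by the injective envelope of that object. By Yoneda's lemma and Theorem~\ref{thm:pas}(2), the natural endomorphism $t$ of the summand is given by an element of $R$. Let $P^{u,\kappa}$ be the monic polynomial with these elements as roots.

If $\rhobar$ is scalar, the same argument shows that $H_0$ and $\VV$ are isomorphic as functors to $\OO$-modules. Fix an isomorphism. By Theorem~\ref{thm:pas}(4), $t$ becomes an element $\tau\in\CC$, and we put $P^{u,\kappa}=t^2-\tr(\tau)t+\det(\tau)$.

In both cases $x_{k,a}(P^{u,\kappa})$ is the characteristic polynomial of $t$ on $\widehat H(\Theta_{k,a})$. So Lemma~\ref{lem:charpoly} gives the result, except for the finitely many $a\neq0$ in each weight for which the Frobenius eigenvalues have ratio $1$ or $p^{\pm1}$. These follow by continuity in $a$. For $x_{k,a}$ this continuity is \cite[Theorem 1.1]{Tor}, and for $P^{u,\kappa}_{k,a}$ it is the continuity of roots.
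\end{proof}

We single out one element $\tau=\tau(u,\kappa)$. In the scalar case it is the element of $\CC$ just defined. If $r=0$ it is the sum of the two roots of $P^{u,\kappa}$. Otherwise it is the root in $R$ congruent to $\lambda+\kappa$.

We shall also use some unit values of $a$.

\begin{lemma}\label{lem:ord}
Suppose that $\lambda\neq0$, that $a$ lifts $\lambda$, that $n\equiv r\bmod p-1$ and that $c=0$. Then the reduction of $\Theta_{k,a}$ is $\pi$.
\end{lemma}
\begin{proof}
Map $\sigma_n$ to the space of functions on $\F_p^2$. The image contains $\sigma_r$. Singular matrices over $\F_p$ kill the kernel and send the image into $\sigma_r$. So $I(\sigma_n)$ has a $T$-stable filtration with one graded piece $I(\sigma_r)$ and with $T=0$ on the others. Hence $T-\lambda$ is injective on $I(\sigma_n)$ with cokernel $\pi$, and the cokernel of $T-a$ is already torsion-free.
\end{proof}

Here $\widehat H(\Theta_{k,a})$ has rank one. The ring $R$ (or $\CC$, in the scalar case) acts on it through a homomorphism $x_{k,a}$, and $x_{k,a}(\tau)$ is the unique unit root of $F_{k,a}$. This homomorphism does not depend on $(u,\kappa)$, since it is also the action on the modules $\Hom_G(\Theta_{k,a}/p^m,J)$, where $J$ is the injective envelope of $\pi$.

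\section{The unit roots of $F_{k,a}$.}

In this section we regard $u$ and $\gamma$ as indeterminates whenever this is convenient. From $(pu-1)X-Y=puX-(X+Y)$ we get
\begin{equation}\label{eq:S}
S_{ij}=(-1)^j\sum_m(-pu)^m\binom jm\binom{n-m}i.
\end{equation}
Let $v_m$ be the column vector with entries $\binom{n-m}i$, and $\phi_m$ the row vector with entries $\binom jm$. The matrix $\smallmat0{1-pu}10$ anticommutes with $\iota$, so
\begin{equation}\label{eq:flip}
F_{k,a}\text{ is unchanged by }(c,\gamma,t)\mapsto(n-c,(-1)^n\gamma,t^{-1}).
\end{equation}

For $N\geq1$ we have $\sum_{i\equiv e}\binom Ni=\frac1{p-1}\sum_{z^{p-1}=1}z^{-e}(1+z)^N$, where $i\equiv e$ is taken modulo $p-1$. Along a progression $N=N_0+j(p-1)$, this sum is constant modulo $p$ and affine in $j$ modulo $p^2$. If $s=[N]\geq1$, then comparing $N=s$ with $N=s+p-1$ gives
\begin{equation}\label{eq:d}
\sum_{i>0,\ i\equiv0}\binom Ni=pd_N,\qquad d_N\equiv\frac{s-N}s\pmod p.
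\end{equation}

\begin{lemma}\label{lem:gram}
Let $c=0$ and $n>s=[n]\geq2$, and put $b=p/a$. Up to a sign and a power of $a$, $F_{k,a}$ is an element $\Phi$ of $\Z_p[t^{\pm1},u,\gamma,a,b]/(ab-p)$ which satisfies $\Phi\equiv t+\gamma-a\bmod b$ and
$$\Phi\equiv\bigl(1+\delta_{s,2}(1-n)\gamma ub\bigr)\Bigl(t+\gamma-t\gamma d_nb-\delta_{s,2}\tbinom n2\gamma b^2(1+\gamma u^2t)\Bigr)\pmod a.$$
\end{lemma}
\begin{proof}
Write the matrix of Definition~\ref{def:F} as $M-a$, and put $\phi=\phi_0-e_0^*$. By~\eqref{eq:S} we have $M=UU'$, where the columns of $U$ and the rows of $U'$ are
$$\begin{array}{cccccc}
te_0+\gamma v_0,&\gamma v_0,&v_1,&pv_2,&pe_{n-2},&p^2\cdot\mathrm{Id},\\[2pt]
e_0^*,&\phi,&-p\gamma u\phi_1,&p\gamma u^2\phi_2,&pt^{-1}e_{n-2}^*,&pM'
\end{array}$$
respectively. Here $M'$ is an integral matrix, and the fifth entries are present only if $s=2$. The binomial sums above give, modulo $p$,
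$$\phi(v_0)\equiv\phi(v_1)\equiv\phi_1(v_0)\equiv0,\quad\phi(v_2)\equiv\delta_{s,2},\quad\phi_1(v_1)\equiv\delta_{s,2}(1-n),\quad\phi_2(v_0)\equiv\delta_{s,2}\tbinom n2.$$
So all rows of $U'U$ but the first are divisible by $p$. Hence $\Phi=-a\det(1-M/a)=-a\det(1-U'U/a)$ lies in the stated ring, and is $t+\gamma-a$ modulo $b$.

Now work modulo $a$. The last block of columns contributes $1$, and the third row contributes the first factor in the statement. Eliminating the fourth and fifth variables leaves $\det\smallmat{t+\gamma}{\gamma}{-\gamma g}{1-\gamma g}=t+\gamma-t\gamma g$, where $g=d_nb+\delta_{s,2}\binom n2b^2(\gamma u^2+t^{-1})$.
\end{proof}

Given an admissible pair, let $\tau_j=\tau((1+p)^ju,(1+p)^{-jr/2}\kappa)$ for $j=0,1,2$. Put
$$\Delta\tau=\tau_1-\tau_0,\qquad\Delta^2\tau=\tau_2-2\tau_1+\tau_0,\qquad\xi=\kappa\,\Delta^2\tau-(\Delta\tau)^2.$$
Let $x=x_{k,a}$ with $a\in\OO$. In all our examples $F_{k,a}$ will be a constant times an element of $\OO[t^{\pm1},u,\gamma]$ whose reduction has simple non-zero roots at the given values of $u$ and $\gamma$. By Hensel's lemma, $x(\tau)$ is then an integral power series in $u$ and $\gamma$ around these values. We write $\tau^\circ$ for the reduction of this series modulo $p$.

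\begin{lemma}\label{lem:diff}
Put $\partial=u\frac{\partial}{\partial u}-\frac n2\gamma\frac{\partial}{\partial\gamma}$. Then
$$x(\Delta\tau)\equiv p\,\partial\tau^\circ\bmod p^2,\qquad x(\Delta^2\tau)\equiv p^2\partial^2\tau^\circ\bmod p^3.$$
In particular $x(\xi)\equiv p^2\bigl(\kappa\,\partial^2\tau^\circ-(\partial\tau^\circ)^2\bigr)\bmod p^3$.
\end{lemma}
\begin{proof}
Multiplying $u$ by $1+z$ multiplies $\gamma$ by $(1+z)^{-n/2}$. This makes $x(\tau)$ an element of $\OO[[z]]$, on which $\partial$ is $(1+z)\frac d{dz}$. Evaluate at $z=0$, $p$ and $2p+p^2$.
\end{proof}

For the rest of this section assume $\lambda\neq0$. We consider the following points, with $a,A\in\OO$. The last two are defined only when $(r,\lambda)=(p-3,1)$. Lemma~\ref{lem:ord} and Theorem~\ref{thm:known} show that they all belong to $\rhobar$.
$$\begin{array}{l|l|l|c|l}
\text{type}&k&a&c&\tau^\circ\\\hline
B_j\ (0\leq j\leq\min(r,2))&r+2+j(p-1)&a\equiv\lambda&0&\lambda-\gamma\\
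C\ (r\leq p-3)&r+p+3&pA,\ A\equiv\lambda/(r+2)&1&\lambda+\gamma u\\
C'&p+3&pA,\ A\equiv1/2&2&1-\gamma^{-1}\\
C''&3p+1&pA,\ A\equiv2&2&1-\frac43\gamma^{-1}+\frac13\gamma u^2
\end{array}$$
Fix a point $x_0$ of type $B_0$, and put $D_x=(x-x_0)/p\bmod p$. Write $\langle u\rangle^{(1-p)/2}=1+p\ell$. Multiplying $u$ by $1+p$ adds $\frac12$ to $\ell$ modulo $p$.

\begin{lemma}\label{lem:first}
The last column of the table is correct. Up to a constant independent of $(u,\kappa)$, the value of $D_x(\tau)$ is
$$\begin{array}{ll}
j\Bigl(\kappa\ell-\dfrac{\kappa^2}{r\lambda}+\dfrac{\delta_{r,1}}{\lambda+\kappa}\Bigr)&\text{for type }B_j,\\[8pt]
\kappa\ell-2\kappa-(r+1)Au\Bigl(1+\dfrac A\kappa\Bigr)-\dfrac{\delta_{r,1}}{\lambda+\kappa}&\text{for type }C,\\[8pt]
-2\kappa\ell-\kappa^2/2&\text{for type }C'.
\end{array}$$
In each of these types the constant takes every value in $\F$ as $a$ varies, and $x(\xi)\equiv0\bmod p^3$. In type $C''$ we have $v(x(\xi))=2$.
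\end{lemma}
\begin{proof}
We write $t$ for the unit root.

\emph{Type $B_j$.} Here $\gamma=-(1-p)\kappa(1+p\ell)^j$. For $j=0$ we have $F_{k,a}=t+p^r/t-a+\gamma$, so
\begin{equation}\label{eq:base}
t\equiv a+(1-p)\kappa-p\delta_{r,1}/(\lambda+\kappa)\pmod{p^2}.
\end{equation}
For $j\geq1$, Lucas's theorem shows that $p\mid\binom ni$ for the indices $i>0$. So all rows of the matrix but the first agree modulo $p$ with those of $-a\cdot\mathrm{Id}$. Eliminating them gives $t\equiv a-\gamma-p\gamma^2d_n/a\bmod p^2$, and $d_n\equiv j/r$ by~\eqref{eq:d}. Now subtract~\eqref{eq:base}.

\emph{Type $C$.} The indices are $1$ and $p$, and $\gamma u=(1-p)\kappa(1+p\ell)$. Put $b_0=\binom np$, which is $1$ modulo $p$. Modulo $p^3$ the two columns of $S$ are $-(v_0-puv_1)$ and $-(v_0-p^2uv_1)$, and $\det(v_0,v_1)=(1-p)b_0$. Therefore, modulo $p^2$,
$$F_{k,a}/p\equiv-(\gamma b_0+pA)(t-A)+\gamma A\bigl(n-pu(n-1)\bigr)+\gamma^2u(1-2p)b_0-p\delta_{r,1}\gamma n/t.$$
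This gives $t\equiv A(n+1)+\gamma u\bmod p$, and then
$$t\equiv A(1+n/b_0)+(1-2p)\gamma u-pnA(u+A/\gamma)-p\delta_{r,1}n/t\pmod{p^2}.$$
Use $n\equiv r+1$ and subtract~\eqref{eq:base}.

\emph{Type $C'$.} By~\eqref{eq:flip} we may use the indices $0$ and $p-1$, with $t^{-1}$ in place of $t$. Put $b_1=(1+p)/2$. After dividing the second row by $p$, the matrix is congruent modulo $p^2$ to
$$\begin{pmatrix}t^{-1}-pA+\gamma&\gamma(1+pu)\\ \gamma b_1&pt-A+\gamma(b_1+pu+pu^2)\end{pmatrix}.$$
Solving for a null vector $(f_0,f_1)$ with $f_0+(1+pu)f_1=1$ gives
$$t+pAt^2\equiv-\frac1\gamma+\frac{(1+pu)b_1}{A-p(t+\gamma u/2+\gamma u^2)}\pmod{p^2}.$$
This gives $\tau^\circ$. At an admissible pair we have $\kappa\equiv-u$, $\gamma u\equiv1$ and $t\equiv1-u$ modulo $p$, while $-1/\gamma\equiv\kappa(1+p-2p\ell)$ modulo $p^2$. So up to a constant, $t\equiv\kappa(1+p-2p\ell)+p(2u-u^2/2)$. Subtract~\eqref{eq:base}.

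The assertion about the constants is visible in these formulae. In all three types $\tau^\circ$ is a constant plus a monomial in $u$ and $\gamma$ whose value is $\kappa$. Hence $x(\xi)\equiv0\bmod p^3$ by Lemma~\ref{lem:diff}.

\emph{Type $C''$.} Apply~\eqref{eq:flip} and Lemma~\ref{lem:gram}, with $s=2$, $n\equiv-1\bmod p$ and $b=1/A$. The first factor is $1+\gamma u\equiv2$. The second gives
$$(1-b^2)t\equiv\tfrac32b-\gamma^{-1}+b^2\gamma u^2\pmod p,$$
and hence $\tau^\circ$. The two monomials in $\tau^\circ$ have values $\frac43\kappa$ and $-\frac13\kappa$, and $\partial$ multiplies them by $-\frac12$ and $\frac52$. So $\partial\tau^\circ=-\frac32\kappa$ and $\partial^2\tau^\circ=-\frac74\kappa$, and $x(\xi)\equiv-4p^2\kappa^2\bmod p^3$.
\end{proof}

\section{Analysis of the tangent space.}\label{sec:tangent}

We now prove part (2) of Theorem~\ref{thm:main}. Let $\mm$ be the maximal ideal of $R$, and let $\tg$ be the space of $\OO$-derivations $R\to\F$. A set of elements generates $R$ topologically if and only if no non-zero element of $\tg$ kills all of them. Since $\OO$ is unramified, any two homomorphisms $x,x':R\to\OO$ give an element $(x-x')/p\bmod p$ of $\tg$.

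\begin{proposition}\label{prop:irred}
Let $\lambda=0$. If $r\geq1$, then $R$ is generated by $\tau_0$ and $\tau_1$ for the pair $(1,1)$, together with any one $\tau(u,\kappa)$ with $u^r\not\equiv1\bmod p$. If $r=0$, it is generated by $\tau_0$ and $\tau_1$ for the two pairs $(1,\pm1)$.
\end{proposition}
\begin{proof}
We know that $\dim\tg=3$. Let $r\geq1$. We use the weights $r+2$ (with $c=0$) and $p+1-r$ (with $c=-r$), and $a\in\{0,p\}$. The determinants are $t+p^r/t-a+\gamma$ and $p^nt+t^{-1}-a+(-1)^n\gamma$.

Changing $a$ from $0$ to $p$ in these two weights gives tangent vectors sending $\tau$ to $1$ and to $-\kappa^2$. Both kill $\Delta\tau$, and our two values of $\kappa^2$ separate them. In the two weights $\partial\tau^\circ$ is $-r\kappa/2$ and $-(r+1)\kappa/2$. So by Lemma~\ref{lem:diff}, comparing the two weights gives a tangent vector which does not kill $\Delta\tau$. The resulting $3\times3$ matrix is invertible.

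Now let $r=0$, so that $\kappa=\pm1$, and put $y=t+t^{-1}$. In weight $2$ we have $x_{2,a}(\tau)=a+(1-p)\kappa$. Varying $a$ gives a tangent vector which sends $\tau$ to $1$ and kills $\Delta\tau$. For $(k,a)=(p+1,0)$ we have $F_{k,a}\equiv1+\gamma y\bmod p$. So $\tau^\circ=-1/\gamma$ and $\partial\tau^\circ=-\kappa/2$.

Finally take $(k,a)=(3p+1,p)$ and $c=1$. The indices are $1,p,2p-1,3p-2$. Modulo $p^2$ the matrix is $pN-\gamma v_0\phi_0+p\gamma uv_1\phi_1$, where $N=\diag(t-1,-1,-1,t^{-1}-1)$. Modulo $p$ we have $v_0=(-1,2,2,-1)$ and $v_1(i)=(1+i)v_0(i)$. Put $m_e=\sum_ii^ev_0(i)/N_{ii}$. Then, modulo $p$,
$$\det N=2-y,\qquad m_0=-3,\qquad m_0m_2-m_1^2=\frac9{2-y}-6.$$
The matrix has rank one modulo $p$, so the neglected terms do not affect its determinant modulo $p^4$. The formula for the determinant of a rank two perturbation gives
$$F_{k,a}/p^3\equiv-\gamma\det N\cdot\bigl(m_0+\gamma u(m_0m_2-m_1^2)\bigr)=3\gamma\bigl(2-y-\gamma u(2y-1)\bigr).$$
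So $\tau^\circ=(2+\gamma u)/(1+2\gamma u)$. As $\gamma u\equiv\kappa$ and $\partial(\gamma u)=\frac32\gamma u$, we get $\partial\tau^\circ=-9\kappa/(2(1+2\kappa)^2)$.

Compare the last two points with $x_{2,0}$. The values of the resulting tangent vectors on $\Delta\tau$, for $\kappa=1$ and $\kappa=-1$, are $(-\frac12,\frac12)$ and $(-\frac12,\frac92)$. These are linearly independent.
\end{proof}

\begin{proposition}
Suppose that $\lambda\neq0$, that $r\leq p-3$, and that $\rhobar$ is not cyclotomic. Put $A=\lambda/(r+2)$. There is a $u$ for which $\lambda^2u^r-1$ and
$$g(u)=2+(r+1)A^2u^{r+1}-\frac{2\delta_{r,1}u}{\lambda^2u^r-1}$$
are non-zero modulo $p$. For such a $u$, the elements $\tau_0$, $\tau_1$ and $\tau(u,-\kappa)$ generate $R$.
\end{proposition}
\begin{proof}
If $r\geq2$, then $(\lambda^2u^r-1)g(u)$ contains the monomial $2\lambda^2u^r$, and no other monomial with the same exponent modulo $p-1$. If $r=1$, the same is true of the monomial $-4\lambda^2A^2u^3$ in $(\lambda^2u-1)^2g(u)$. So these functions do not vanish identically on $\F_p^\times$, and $u$ exists. Both pairs $(u,\pm\kappa)$ are admissible.

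We evaluate three tangent vectors on $\tau(u,\kappa)$, on $\tau(u,\kappa)-\tau(u,-\kappa)$ and on $\Delta\tau$, using Lemma~\ref{lem:first}. A suitable point of type $B_0$ gives $(1,0,0)$. The difference between types $C$ and $B_1$ gives $(*,-2\kappa g(u),0)$. Type $B_1$ gives $(*,*,\kappa/2)$. Since $\dim\tg=3$, we are done.
\end{proof}

In the remaining cases our points do not span $\tg$, and we must work to second order. If $g\in\mm^2$, then expanding $g$ around $x_0$ gives a polynomial $Q_g$ on $\tg$, of degree at most two, with
\begin{equation}\label{eq:quad}
x(g)\equiv p^2Q_g(D_x)\pmod{p^3}\qquad\text{for all }x:R\to\OO.
\end{equation}
Note also that $x_0(\xi)\in p^2\OO$. So if every element of $\tg$ kills $\xi$, then $\xi\in\mm^2$.

\begin{proposition}
Suppose that $\lambda\neq0$ and $r=p-2$. Choose an admissible pair with $2\kappa\not\equiv\lambda^{-1}-\lambda$. Then the coefficients of the three polynomials attached to $\tau_0$, $\tau_1$ and $\tau_2$ generate $R$.
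\end{proposition}
\begin{proof}
Such a pair exists, because $\kappa$ has $2(p-1)$ possible residues and we exclude at most three.

Suppose first that $\lambda\neq\pm1$. The $D\in\tg$ for which $x_0+pD$ is a sum of two characters modulo $p^2$ form a subspace $\tg'$ of dimension at most $\dim\Hom(\GQp,\F)=2$. Points of type $B_j$ are reducible, by Theorem~\ref{thm:pas}(1) and the faithfulness of $\VV$. By Lemma~\ref{lem:first} they fill three parallel lines in $\tg'$, the elements $\tau_0$ and $\tau_1$ give coordinates on $\tg'$, and $\tg'$ kills $\xi$. It is thus enough to prove that $\xi\notin\mm^2$. If $\xi\in\mm^2$, then $Q_\xi$ vanishes on the three lines, and so on $\tg'$.

Take $x=x_{p+2,pA}$, with $c=1$ and $A\in\OO$ lifting $\lambda+\lambda^{-1}$. By \cite[Lemma 4.1]{BG}, the image of $T$ on $I(\sigma_p)$ is induced from the span of $X^p$ and $Y^p$. Hence $\Theta_{k,a}/p$ is a quotient of $I(\sigma_{p-2})$. Decomposing the surjection into generalised eigenvectors for $T$ shows that $\Theta_{k,a}/p\cong\pi\oplus\pi'$. So $V_{k,a}$ has a lattice whose off-diagonal matrix entries are divisible by $p$. Its diagonal entries are then characters modulo $p^2$, and $D_x\in\tg'$.

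On the other hand, the indices are $1$ and $p$, and~\eqref{eq:S} gives
$$F_{k,a}/p\equiv(t-A-\gamma-\gamma u)(t^{-1}-\gamma)-\gamma^2\pmod p.$$
Thus $z=\tau^\circ-\gamma^{-1}$ satisfies $z+z^{-1}=A+\gamma u-\gamma^{-1}$. Here $\partial\gamma=0$ because $n=p$, and at our pair $\gamma u\equiv\gamma^{-1}\equiv\kappa$ and $z=\lambda$. With $e=\lambda-\lambda^{-1}$ we find $\partial\tau^\circ=\kappa\lambda/e$ and $\partial^2\tau^\circ=\kappa\lambda/e-2\kappa^2/e^3$. So
$$x(\xi)\equiv-p^2\kappa^2(e+2\kappa)/e^3\not\equiv0\pmod{p^3},$$
which contradicts~\eqref{eq:quad}.

Now suppose that $\lambda=\pm1$, and put $X_j=\tau_j-x_0(\tau_j)\in\CC$. The derivations of $\CC$ coming from types $B_0$ and $B_1$ show that $X_0$ and $X_1$ form a basis of $\mathfrak n/(p,\mathfrak n^2)$, and that $X_2=2X_1-X_0$ there. So $X_0$ and $X_1$ generate $\CC$ topologically, and traces of words in them generate $R$.

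A word of length at least three contains a square after a cyclic permutation. By the Cayley--Hamilton identity its trace lies in $\mm^2$. Hence $R$ is generated by $\tr X_0$, $\tr X_1$, $\tr X_0^2$, $\tr X_1^2$ and $\tr X_0X_1$. Moreover
$$\tr X_2^2\equiv\tr X_0^2+4\tr X_1^2-4\tr X_0X_1\pmod{(p,\mm^2)},$$
so the last generator may be replaced by $\tr X_2^2$. All five are then polynomials in the coefficients of our three polynomials.
\end{proof}

There remains the cyclotomic case. Twisting by $\mu_{-1}$ changes the signs of $\lambda$, $a$, $\kappa$ and $t$, so we may assume that $\lambda=1$. Now $\dim\tg=4$. The filtration argument in the next proof follows Kisin~\cite{Kis}.

\begin{lemma}\label{lem:hyper}
There is a hyperplane $\tg'\subset\tg$ which contains $D_x$ for every $x$ of type $B_0$, $B_1$, $B_2$, $C$, $C'$ or $C''$.
\end{lemma}
\begin{proof}
Fix an admissible pair. Put $x$ in a family $(\Theta_h,x_h)$ by adding $h$ to $a$ (in type $B_j$) or to $A$ (in the other types). Here $h$ runs over the maximal ideal of $\Zpbar$, and all these points belong to $\rhobar$. The computation of $\tau^\circ$ in Lemma~\ref{lem:first} is valid with $h$ as a variable. It shows that the unit root is simple, and is a power series $\tau(h)\in\OO[[h]]$ which is non-constant modulo $p$.

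\emph{Step 1: the $x_h$ are specialisations of a homomorphism $\varphi:R\to\OO[[h]]$.} Evaluate the matrix of Definition~\ref{def:F} at $t=\tau(h)$. Choose a left null vector $y$ over $\OO[[h]]$ whose entries have no common factor, and let $N$ be the ideal they generate. For each $h$ we have $y(h)\neq0$. After a suitable choice of basis of $\widehat H(\Theta_h)[1/p]$, the images there of the $e_i$ are the entries of $y(h)$.

Take a finite set of values of $h$ and an integer $m\geq1$. The image of $I(\Symm^n\OO[h]^2)$ in $\bigoplus_h\Theta_h/p^m$ is an object of $\BB$. By exactness, its $H_0$ is the image of $N$ in $\bigoplus_hH_0(\Theta_h/p^m)$, so this image is stable under $R$. Since $N$ is compact, it follows that $N$ is stable under multiplication by the function $h\mapsto x_h(g)$, for each $g\in R$. As $\OO[[h]]$ is a normal noetherian domain, this function belongs to $\OO[[h]]$.

\emph{Step 2: the reduction of $\varphi$.} Write $h$ for $T-1$. By Lemma~\ref{lem:matrix}, $H_0$ of $I(\Symm^r\OO^2)/(p,h)^m$ is free of rank one over $\OO[h]/(p,h)^m$. The action of $R$ on these modules gives $\varphi_0:R\to\OO[[h]]$. It is surjective because $\varphi_0(\tau)\equiv1+\kappa+h\bmod p$, and $x_0$ factors through it. Let $\pp$ be the kernel of its reduction modulo $p$. We claim that $\varphi(\pp)\subset p\OO[[h]]$.

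A composition series of $\sigma_n$ induces a filtration of $\Theta_h/p$ with at most $n+1$ steps. Each graded piece is a finite length quotient of a sum of copies of $I(\sigma)$, for some irreducible $\sigma$. Decompose into generalised eigenvectors for $T$, and use the classification of~\cite{BL}. If $\sigma\neq\sigma_r$, the piece has no factor $\pi$, so its $H_0$ vanishes. If $\sigma=\sigma_r$, the piece is a quotient of a sum of copies of some $I(\sigma_r)/(T-1)^m$, so its $H_0$ is killed by $\pp$. Hence $v(x_h(g))\geq1/(n+1)$ for all $g\in\pp$ and all $h$. Letting $v(h)$ tend to $0$ proves the claim.

\emph{Step 3.} Write $R=\OO[[X_1,\dots,X_4]]/(f)$, with $\ker\varphi_0=(X_1,X_2,X_3)$ and $\varphi_0(X_4)=h$. By Theorem~\ref{thm:pas}(3), $f$ lies in the square of the maximal ideal, and its quadratic part modulo $p$ is non-degenerate. So
$$f\equiv X_4w\pmod{(p,X_1,X_2,X_3)^2},\qquad w=\sum_{i=1}^3w_i(X_4)X_i,$$
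where some $w_i$ is a unit. By Step 2, $p^2$ divides $\varphi(X_4)\varphi(w)$. Also $p\nmid\varphi(X_4)$, since $\varphi(\tau)$ is non-constant modulo $p$. So $p^2\mid\varphi(w)$, and we may take $\tg'=\{D:D(w)=0\}$.
\end{proof}

\begin{proposition}
If $\rhobar$ is cyclotomic, then $R$ is generated by $\tau_0$, $\tau_1$ and $\tau_2$ for $u=-1$, together with $\tau$ for $u=2$.
\end{proposition}
\begin{proof}
Here $r\equiv-3$ and $\kappa\equiv-u$ modulo $p$. Lemma~\ref{lem:first} therefore gives $D_x(\tau)=z_0+z_1\kappa\ell+z_2\kappa^2$, where $z_0$ is arbitrary and
$$(z_1,z_2)=(j,j/3)\text{ in type }B_j,\qquad(1,0)\text{ in type }C,\qquad(-2,-\tfrac12)\text{ in type }C'.$$
These vectors span the three-dimensional space $\tg'$ of Lemma~\ref{lem:hyper}, and $z_0,z_1,z_2$ are coordinates on it. It follows that no non-zero element of $\tg'$ kills all our elements, and that $\tg'$ kills $\xi$. Once again it suffices to prove that $\xi\notin\mm^2$.

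Any polynomial of degree at most two on $\tg'$ which vanishes on the five lines just listed is a constant multiple of $(z_1-3z_2)(z_1-6z_2-1)$. Apply the construction of~\eqref{eq:quad} to the relation $f$ defining $R$. We get a polynomial $Q_f$ which vanishes at $D_x$ for every $x:R\to\OO$. Its restriction to $\tg'$ is non-zero, because a non-degenerate quadratic form in four variables does not vanish on a hyperplane.

If $\xi\in\mm^2$, then $Q_\xi$ also vanishes on the five lines, by Lemma~\ref{lem:first}. So it is a multiple of $Q_f$ on $\tg'$. For $x$ of type $C''$ we have $D_x\in\tg'$, and hence $p^3\mid x(\xi)$. This contradicts Lemma~\ref{lem:first}.
\end{proof}

\begin{corollary}
Theorem~\ref{thm:main} and Corollary~\ref{cor:cong} hold.
\end{corollary}
\begin{proof}
The theorem follows from Proposition~\ref{prop:one} and the four propositions of this section.

As $p$ is odd, a congruence of traces implies a congruence of determinants, and the latter says that $p(k-k')\in I$. Under this condition the characters $\eta$ for $k$ and $k'$ agree modulo $I$. Since traces generate $R$ topologically, $V_{k,a}\equiv V_{k',a'}\bmod I$ is then equivalent to $x_{k,a}\equiv x_{k',a'}\bmod I$. Now apply the theorem.
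\end{proof}

\section{The case $0<v(a)<1$.}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
By Theorem~\ref{thm:BG} we may take $\lambda=0$ and $c=0$. We claim that
\begin{equation}\label{eq:small}
x_{k,a}(\tau)\equiv a+\frac{\kappa}{1+\kappa\,y(k,a)}\pmod p.
\end{equation}
This is immediate if $k=r+2$. Otherwise, Lemma~\ref{lem:gram} and Hensel's lemma express the unit root as an element $t$ of $\OO[[a,b]]/(ab-p)$. We have $\gamma\equiv-\kappa\bmod p$, and $\gamma^2u^2\equiv1\bmod p$ if $r=2$. Hence
$$t\equiv a+\kappa\pmod b,\qquad\frac1t\equiv\frac1\kappa+\frac{d_nb}{1-\delta_{r,2}\binom n2b^2}\pmod a.$$
Since $(a)\cap(b)=(p)$ in this ring, the claim follows from~\eqref{eq:d}.

Write $y=y(k,a)$ and $y'=y(k',a')$. By~\eqref{eq:small},
$$x_{k,a}(\tau)-x_{k',a'}(\tau)\equiv(a-a')-\frac{\kappa^2(y-y')}{(1+\kappa y)(1+\kappa y')}\pmod p.$$
As $\kappa^2$ takes at least two values modulo $p$, these differences all lie in $I$ if and only if $a-a'$ and $y-y'$ do. Corollary~\ref{cor:cong} now gives the first assertion. For the second, note that $y(r+2,a)=0$ and $v(y(k,a))=v(k-r-2)+1-v(a)$.
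\end{proof}

\begin{corollary}
Let $f$ and $f'$ be normalised cuspidal eigenforms of trivial character and levels prime to $p$. Suppose that their weights satisfy $k\equiv k'\not\equiv2,3\bmod p-1$, and that their $T_p$-eigenvalues $a$ and $a'$ have valuations in $(0,1)$. Then $\rho_f$ and $\rho_{f'}$ have isomorphic restrictions to $\GQp$ over $\Zpbar/p\Zpbar$ if and only if $a\equiv a'$ and $y(k,a)\equiv y(k',a')$ modulo $p\Zpbar$.
\end{corollary}
\begin{proof}
The restrictions are $V_{k,a}$ and $V_{k',a'}$, whose reductions are irreducible. Apply Corollary~\ref{cor:small} with $I=p\Zpbar$.
\end{proof}

\end{document}
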